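\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{{\sc Proposition}}
\newtheorem{lem}[prop]{{\sc Lemma}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\gen}{\mathfrak g}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Nodal domains of individual eigenfunctions]{A power lower bound on the number of nodal domains of individual eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every even or odd eigenfunction of eigenvalue $\lambda$ has at least $c\lambda^{1/4}$ nodal domains on a hyperbolic surface of genus $\gen$ with a reflection whose fixed set has length at least $C\gen\log\gen$. The same holds for all nearby invariant metrics of variable curvature, and for all Neumann eigenfunctions of all cocompact hyperbolic triangle groups. No subsequence is discarded, and neither arithmeticity nor quantum unique ergodicity is assumed. The proof shows that having few sign changes on the fixed set imposes an inequality on the semiclassical measure which no invariant measure of full support can satisfy.
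\end{abstract}
\maketitle

\section{Introduction}

Ghosh, Reznikov and Sarnak \cite{GRS} observed that on a surface with a reflection, nodal domains can be counted by counting sign changes along the fixed geodesics. Assuming the Lindel\"of hypothesis, they deduced a power lower bound for Hecke--Maass forms on the modular surface. Jung and Zelditch \cite{JZ} treated negatively curved surfaces with a reflection, and showed that the number of nodal domains tends to infinity along a subsequence of density one. Zelditch \cite{Z} then obtained the rate $(\log\lambda)^K$, $K<\frac16$, along such a subsequence. He distinguished two problems: to give a rate, and to give any lower bound at all for the entire sequence.

The unconditional results on the second problem rest on quantum unique ergodicity (QUE). Jang and Jung \cite{JJ} proved that QUE forces the nodal count to tend to infinity, and applied this to Hecke eigenfunctions of arithmetic triangle groups. Zenz \cite{Ze} recently obtained $\lambda^{1/12-\epsilon}$ nodal domains meeting a fixed segment, for every even Hecke--Maass cusp form on the modular surface. In general QUE remains a conjecture. We know of no earlier result showing that the count tends to infinity along the entire sequence on a non-arithmetic hyperbolic surface, or for an open set of metrics. In this article we prove a power lower bound for the entire sequence in both situations.

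Let $(M,g)$ be a closed connected oriented surface of genus $\gen$ and of negative curvature. Eigenfunctions are real and normalized,
$$\Delta u=-\lambda u,\qquad \|u\|_{L^2(M)}=1,$$
and $N(u)$ is the number of components of $\{u\ne0\}$. A \emph{reflection} is an orientation reversing isometric involution $\sigma$ with $\Fix(\sigma)\neq\emptyset$. Its fixed set is a disjoint union of simple closed geodesics, which need not separate $M$. Let $\mathcal M_{M,\sigma}$ be the space of smooth negatively curved $\sigma$-invariant metrics.

\begin{theorem}\label{main}
There are absolute constants $C_0,\epsilon_0>0$ with the following property. Let $\sigma$ be a reflection of a hyperbolic surface $(M,g_0)$ of genus $\gen$. Suppose that
\begin{itemize}
\item[(a)] $\Fix(\sigma)$ has length at least $C_0\,\gen\log\gen$, or more generally that
\item[(b)] $\Fix(\sigma)$ is crossed by a closed geodesic of length at most $\epsilon_0\gen^{-2}$.
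\end{itemize}
Then for each $g$ in a $C^2$ neighborhood of $g_0$ in $\mathcal M_{M,\sigma}$ there is $c_g>0$ such that \emph{every} eigenfunction with $u\circ\sigma=\pm u$ satisfies
$$N(u)\ge c_g\,\lambda^{1/4}.$$
\end{theorem}

The boundary lengths of $M/\sigma$ can be prescribed freely, so the theorem gives a non-empty open set of metrics for each topological type of $(M,\sigma)$. A generic metric in $\mathcal M_{M,\sigma}$ has simple spectrum (see \cite{JZ,Z}), and then every eigenfunction is even or odd.

\begin{theorem}\label{tri}
Let $\mathcal T$ be a compact hyperbolic triangle with angles $\pi/n_1$, $\pi/n_2$, $\pi/n_3$, where the $n_i$ are integers. Every Neumann eigenfunction of $\mathcal T$ has at least $c_{\mathcal T}\lambda^{1/4}$ nodal domains, with $c_{\mathcal T}>0$. For all but finitely many of these triangles, so does every Dirichlet eigenfunction.
\end{theorem}

\begin{rem}
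We do not prove Theorem \ref{main} for all metrics in $\mathcal M_{M,\sigma}$. The criterion we use (Proposition \ref{CRIT}) fails when all geodesic arcs from $\Fix(\sigma)$ to itself are long. Nor should the exponent be sharp: random wave heuristics predict about $\lambda^{1/2}$ sign changes on $\Fix(\sigma)$ and about $\lambda$ nodal domains.
\end{rem}

\subsection{Notations for Cauchy data and semiclassical measures}

To treat both theorems at once, fix a finite non-empty set $\mathcal S$ of reflections of $(M,g)$. Let $H$ be the disjoint union of their fixed sets, with arclength $s$ and $D=-i\partial_s$. We call $u$ even if $u\circ\sigma=u$ for all $\sigma\in\mathcal S$, and odd if $u\circ\sigma=-u$ for all $\sigma\in\mathcal S$. Put $h=\lambda^{-1/2}$. The Cauchy datum of $u$ is
$$f=Ru,\qquad Ru=u|_H\ \text{(even case)},\qquad Ru=h\partial_{n}u|_H\ \text{(odd case)},$$
where $\partial_n$ is a unit normal derivative. We write
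$$\gamma(\xi)=\sqrt{1-\xi^2},\qquad \Lambda(\xi)=\max(1-|\xi|,0).$$
In exponents of $\gamma$, the upper sign always refers to the even case.

Any sequence of eigenfunctions with $h\to0$ has a subsequence with a semiclassical measure $\mu$. This is a probability measure on $S^*M$ invariant under the geodesic flow \cite[Ch.~5]{Zw}. For even or odd eigenfunctions it is also invariant under $\mathcal S$. The only further fact about $\mu$ that we need is the following theorem of Dyatlov, Jin and Nonnenmacher, first proved in constant curvature in \cite{DJ}.

\begin{theorem}[{\cite[Theorem 3]{DJN}}]\label{support}
On a closed connected negatively curved surface, every semiclassical measure gives positive mass to every non-empty open subset of $S^*M$.
\end{theorem}

A unit covector transversal to $H$ determines a point $(s,\xi)$ of $B^*H=H\times(-1,1)$, where $\xi$ is its tangential component. The \emph{flux} of $\mu$ is the measure $m$ on $B^*H$ for which $m(E)$ is the $\mu$-average number of crossings of $H$ in unit time with $(s,\xi)\in E$. It is finite, because successive crossings of a simple closed geodesic are separated by a definite time. The two covectors over $(s,\xi)$ are exchanged by a reflection, so each direction of crossing carries half of $m$. Hence every local Poincar\'e map from $H$ to $H$ preserves $m$. Such a map also preserves $|ds\wedge d\xi|$.

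\subsection{Main new steps of the proof}

The argument of \cite{JZ,Z} compares $|\int f|$ with $\int|f|$, and both quantities are estimated by averaging over the spectrum. Jang and Jung \cite{JJ} use instead that a function of one sign has a positive definite frequency distribution, a property which the Liouville limit lacks. Quantitative forms of their idea appear in \cite{JY,Ze}. We also start from positivity, but we must exclude an unknown measure $\mu$. There are three ingredients.

\begin{itemize}
\item[(i)] If $f$ has $o(h^{-1/2})$ sign changes, then frequency $0$ dominates every other frequency by a definite factor.
\item[(ii)] The geodesic flow moves mass from frequency $0$ to other frequencies. Alternating this with (i) amplifies the mass near frequency $0$. A contradiction results if the amplification exceeds the spreading of the geodesics.
\item[(iii)] On the surfaces of Theorems \ref{main} and \ref{tri}, it does.
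\end{itemize}

\begin{prop}\label{POS}
Consider a sequence of even, resp.\ odd, eigenfunctions with a semiclassical measure of flux $m$. Suppose that $f$ has $o(h^{-1/2})$ sign changes on $H$. Then there is a finite measure $\nu=\int\nu_s\,d\bar\nu(s)$ on $H\times[-1,1]$, equal to $2\gamma^{\mp1}m$ on $B^*H$, with the following property. For each $r>0$ and $\bar\nu$-almost every $s$, the function
$$\Phi_r(s,\zeta)=\int\Lambda\Big(\frac{\xi-\zeta}{r}\Big)^2d\nu_s(\xi)$$
satisfies $\Phi_r(s,\zeta)\le\Phi_r(s,0)$ for all $\zeta$, and for all integers $n\ge1$,
\begin{equation}\label{fejer}
\Phi_r(s,\zeta)\le\cos^2\Big(\frac{\pi}{n+2}\Big)\Phi_r(s,0)\qquad\text{if }(n+1)|\zeta|\ge1+r.
\end{equation}
\end{prop}

The cosine is the constant of Fej\'er \cite{F} and Boas--Kac \cite{BK} for non-negative band-limited functions. Accordingly, we define an upper semicontinuous function on $(-1,1)$ by
$$\theta(\xi)=\cos\frac{\pi}{\lfloor1/|\xi|\rfloor+2},\qquad\theta(0)=1.$$

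A \emph{step} from $x\in H$ to $x'\in H$ is a geodesic segment, of length $d\ge0$, which leaves $H$ perpendicularly at $x$ and arrives at $x'$ with tangential component $\xi\in(-1,1)$. It may cross $H$ on the way. We exclude only the trivial case $d=\xi=0$. Let $j\geq 1$ be the value at time $d$ of the solution of the Jacobi equation with initial value $1$ and initial derivative $0$. In curvature $-1$ this is $\cosh d$. The \emph{cost} of the step is
\begin{equation}\label{cost}
\theta(\xi)^2j\quad\text{(even case)},\qquad \frac{\theta(\xi)^2j}{1-\xi^2}\quad\text{(odd case)}.
\end{equation}
A \emph{chain} is a finite sequence of steps, each starting where the previous one ends, and its cost is the product of their costs. A chain is not a billiard trajectory, since it restarts perpendicularly after each step.

We say that the \emph{return condition} holds, for a given parity, if there is a non-empty compact set $G\subset H$ such that every point of $G$ is joined to an interior point of $G$ by a chain of cost less than $1$.

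\begin{prop}\label{CRIT}
If the return condition holds for a parity, then there is $c>0$ such that the Cauchy datum of every eigenfunction of that parity, with $\lambda$ large enough, has at least $c\lambda^{1/4}$ sign changes on $H$.
\end{prop}

For a triangle $\mathcal T$, let $\Gamma$ be the group generated by the reflections in its sides. By Selberg's lemma it has a torsion-free, orientation preserving, normal subgroup $\Gamma_0$ of finite index. We take $M=\Gamma_0\backslash\mathbb H^2$ and let $\mathcal S$ consist of the images of all reflections in $\Gamma$. In Theorem \ref{main} we take $\mathcal S=\{\sigma\}$.

\begin{prop}\label{GEO}
The return condition holds for both parities in the setting of Theorem \ref{main}. It holds in the even case for all the triangles of Theorem \ref{tri}, and in the odd case for all but finitely many.
\end{prop}

The passage from sign changes to nodal domains is topological, and is given in \S\ref{CONCLUSION}.

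\section{Proof of Proposition \ref{POS}}

Put $P=-h^2\Delta$ and $Q=1+h^2\partial_s^2$. In the even case we have no uniform bound for $f$ in $L^2(H)$, because of geodesics nearly tangent to $H$. As in \cite{CTZ,JJ}, we suppress these with the weight $Q$ and set
$$v=Qf\ \text{(even case)},\qquad v=f\ \text{(odd case)}.$$
In this section we work on one component of $H$ at a time, and parity refers to the corresponding reflection.

\subsection{Rellich identity}

The following is the argument of \cite{CTZ}, applied to an arbitrary semiclassical measure.

\begin{lem}\label{REL}
For real $\varphi\in C^\infty(H)$ and real $\chi\in C_0^\infty(\R)+\R$,
\begin{equation}\label{vmeas}
\int_H\varphi\,|\chi(hD)v|^2ds\ \longrightarrow\ 2\int_{B^*H}\varphi\,\chi^2\gamma^{2\pm1}dm.
\end{equation}
In particular $v$ is bounded in $L^2(H)$. Moreover, for real $\chi\in C_0^\infty(-1,1)$ and all $U\in C^\infty(M)$,
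\begin{equation}\label{trace}
\|\chi(hD)RU\|_{L^2(H)}\le C_\chi\big(\|U\|+h^{-1}\|(P-1)U\|\big).
\end{equation}
\end{lem}

\begin{proof}
In Fermi coordinates the metric is $dy^2+w(s,y)^2ds^2$, with $w=1$ and $\partial_yw=0$ at $y=0$. Let $(\xi,\eta)$ be dual to $(s,y)$. Let $A$ be a semiclassical pseudodifferential operator on $H$ with principal symbol $a$. Put $B=\beta(y)A\,h\partial_y$, where $\beta$ is a cutoff equal to $1$ near $0$, and put $e=(P-1)U$. On $H$ we have $-h^2\partial_y^2U=QU+e$. Green's formula in $\{y>0\}$ therefore gives
\begin{multline}\label{rellich}
\langle AQU,U\rangle_H+\langle Ah\partial_yU,h\partial_yU\rangle_H\\
=-h^{-1}\Big(\langle[P,B]U,U\rangle_{y>0}+\langle e,B^*U\rangle_{y>0}-\langle BU,e\rangle_{y>0}\Big).
\end{multline}
Here $B^*$ is the formal adjoint. The term $\langle Ae,U\rangle_H$ has cancelled against the boundary term produced by integrating $\langle Be,U\rangle_{y>0}$ by parts.

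To prove \eqref{trace} we may replace $U$ by its even, resp.\ odd, part. Take for $A$ the Fourier multiplier with symbol $\chi^2/(1-\xi^2)$, resp.\ $\chi^2$. The left side of \eqref{rellich} is then $\|\chi(hD)RU\|^2$. In semiclassical Sobolev spaces, $h^{-1}[P,B]:H_h^2\to L^2$ and $B,B^*:H_h^1\to L^2$ are uniformly bounded. Since $\|U\|_{H^2_h}\le C(\|U\|+\|e\|)$, we obtain \eqref{trace}.

Now let $U=u$, so that $e=0$. Since $u$ is microlocalized on $S^*M$, the operator $h^{-1}[P,B]$ acts on it as a pseudodifferential operator with principal symbol $2X(\beta a\eta)$, where $X$ generates the geodesic flow. This symbol vanishes at $y=\eta=0$, because $X\eta=0$ there. The rest of $\{y=0\}$ is transversal to the flow, and so is $\mu$-null. Consequently
$$\lim_{\delta\to0}\ \limsup_{h\to0}\big\|\one_{|y|\le\delta}\,h^{-1}[P,B]u\big\|=0,$$
and we may pass to the limit in \eqref{rellich} in spite of the sharp cutoff. The right side tends to
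$$-2\int_{y>0}X(\beta a\eta)\,d\mu=2\int_{B^*H}a\gamma\,dm.$$
To see this equality, note that along an orbit the function $\one_{y>0}\,\beta a\eta$ jumps by $a|\eta|=a\gamma$ at each crossing of $H$, while its total change in unit time has $\mu$-average zero. Taking $A=Q\chi(hD)\varphi\chi(hD)$, resp.\ $A=\chi(hD)\varphi\chi(hD)$, proves \eqref{vmeas}.
\end{proof}

\subsection{Non-concentration on small sets}

The next lemma takes the place of the sup norm estimate in \cite{Z}, and is the source of the exponent $\frac14$. The splitting into short and long times is the usual one \cite{Be,CS}.

\begin{lem}\label{SMALL}
If $E_h\subset H$ has measure $o(h^{1/2})$, then $\|v\|_{L^2(E_h)}\to0$.
\end{lem}

\begin{proof}
By \eqref{vmeas}, $\lim\|(1-\chi(hD))v\|$ can be made arbitrarily small with $\chi\in C_0^\infty(-1,1)$. Absorbing $Q$ into $\chi$, we see that it suffices to prove $\|\chi(hD)f\|_{L^2(E_h)}\to0$ for each real $\chi\in C_0^\infty(-1,1)$.

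Choose a real Schwartz function $\Psi$ with $\Psi(0)=1$ and $\hat\Psi$ of compact support. For $T\ge1$ put
$$S=\chi(hD)R\,\Psi\big(T(\sqrt{-\Delta}-h^{-1})\big),$$
so that $Su=\chi(hD)f$. We have $\Psi(T\tau)^2=T^{-1}\int k(t/T)e^{it\tau}dt$ with $k\in C_0^\infty$. A fixed smooth partition of unity splits this integral as $k_0(\tau)+k_1(\tau)$, the two parts coming from $|t|\le1$ and from $|t|\ge\frac12$. This splits $SS^*$ into two operators.

We have $|k_0(\tau)|\le CT^{-1}(1+|\tau|)^{-4}$. By \eqref{trace} and its adjoint, the first operator has norm at most
$$C\sup_{\tau\ge0}|k_0(\tau-h^{-1})|\,\big(1+h^{-2}(h^2\tau^2-1)^2\big)\le C/T.$$

In $k_1(\sqrt{-\Delta}-h^{-1})$ we may replace $e^{it\sqrt{-\Delta}}$ by $2\cos t\sqrt{-\Delta}$, with an error whose kernel is $O(h^\infty)$ in $C^\infty$. There are no conjugate points, so the Hadamard parametrix applies on the universal cover (\cite{Be}, \cite[\S3.6]{So}). For $\frac12\le|t|\le CT$, it expresses the kernel of $\cos t\sqrt{-\Delta}$, up to a smooth function, as a finite sum of integrals $\int e^{i\tau(d-|t|)}b\,d\tau$. Here $d$ is the distance between lifts of the two points, and $b$ is a symbol of order $\frac12$ in $\tau$ supported in $d\ge\frac14$. The $t$-integral localizes $|\tau|$ to $h^{-1}+O(1)$, with rapidly decaying tails. So the kernel of $k_1(\sqrt{-\Delta}-h^{-1})$ and its $h\partial$-derivatives are $O_T(h^{-1/2})$. As $\chi(hD)$ is convolution with a kernel bounded in $L^1$, the kernel of the second operator is also $O_T(h^{-1/2})$.

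It follows that
$$\|\chi(hD)f\|^2_{L^2(E_h)}\le\|\one_{E_h}SS^*\one_{E_h}\|\le C/T+C_Th^{-1/2}|E_h|.$$
Let $h\to0$ and then $T\to\infty$.
\end{proof}

\subsection{Removing the sign changes}

Recall that a bounded sequence $F$ in $L^2(H)$ has semiclassical measure $\nu$ if $\int\varphi|\chi(hD)F|^2ds\to\int\varphi|\chi|^2d\nu$ for all continuous $\varphi$ and all continuous compactly supported $\chi$.

\begin{lem}\label{ONESIGN}
Under the hypotheses of Proposition \ref{POS}, there are functions $F\ge0$, bounded in $L^2(H)$, which along a subsequence have a semiclassical measure $\nu$ supported in $|\xi|\le1$ and equal to $2\gamma^{\mp1}m$ on $B^*H$.
\end{lem}

\begin{proof}
Let $Y$ be the set of sign changes and let $E$ be its $6h$-neighborhood, so that $|E|=o(h^{1/2})$. By cutting off and mollifying the sign of $f$, we find $b\in C^\infty(H)$ with
$$bf\ge0,\qquad |b|\le1,\qquad |hb'|+|h^2b''|\le C,$$
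such that $b=0$ within $4h$ of $Y$ and $|b|=1$ off $E$. Put $F=bf$.

For fixed $t$, the function $b-b(\cdot+ht)$ is supported on a set of measure $o(h^{1/2})$. For $\chi\in C_0^\infty(\R)$, the operator $\chi(hD)$ is an integral of translations by $ht$ against a fixed Schwartz function of $t$. Lemma \ref{SMALL} and dominated convergence thus give
$$\|[\chi(hD),b]v\|\to0,\qquad\|\chi(hD)v\|_{L^2(E)}\to0.$$
Hence $bv$ has the same semiclassical measure $2\gamma^{2\pm1}m$ as $v$. This settles the odd case.

In the even case, fix $s$ in the support of $b$. The function $\phi(t)=f(s+ht)$ has one sign on $[-4,4]$ and solves $\phi''+\phi=v(s+ht)$. Integration by parts gives
\begin{align*}
\phi(t_0)+\phi(t_0+\pi)&=\int_0^\pi v(s+ht_0+ht)\sin t\,dt,\\
\phi(\pi/2)-\phi'(0)&=\int_0^{\pi/2}v(s+ht)\cos t\,dt.
\end{align*}
For $t_0=0$ and $t_0=-\pi/2$, the two terms on the left of the first line have the same sign. Therefore
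$$|f(s)|+|hf'(s)|\le3v^*(s),\qquad v^*(s)=\int_{-4}^4|v(s+ht)|\,dt.$$
So $F$ is bounded in $L^2$, and a subsequence has a semiclassical measure $\nu$. By Lemma \ref{SMALL} again,
$$\|QF-bv\|=\|2h^2b'f'+h^2b''f\|\le C\|v^*\|_{L^2(E)}\to0.$$
Thus $(1-\xi^2)^2\nu=2\gamma^3m$, which is the assertion.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{POS}}

The function $\Lambda(\cdot/r)$ is the Fourier transform of an integrable function $K_r\ge0$. Put
$$F_\zeta(s)=\Lambda\Big(\frac{hD-\zeta}{r}\Big)F(s)=\int K_r(t)e^{i\zeta t}F(s-ht)\,dt.$$
Since $F\ge0$, we have $|F_\zeta|\le F_0$.

Now let $(n+1)|\zeta|\ge1+r$, and write $\vartheta=\cos\frac{\pi}{n+2}$. The measure
$$\omega=\frac1{n+2}\sum_{l=0}^{n+1}(\vartheta-\cos x_l)\,\delta_{x_l},\qquad x_l=\frac{(2l+1)\pi}{n+2},$$
is non-negative. Its Fourier coefficients $\omega_k=\int e^{-ikx}d\omega$ satisfy $\omega_0=\vartheta$, $\omega_{\pm1}=-\frac12$, $\omega_k=0$ for $2\le|k|\le n$, and $|\omega_k|\le1$. Its Fej\'er means $p_L(x)=\sum_{|k|<L}(1-|k|/L)\omega_ke^{ikx}$ are non-negative, so
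$$\int K_r(t)\,p_L(\zeta t+\alpha)F(s-ht)\,dt\ge0$$
for every $\alpha$. Choosing $\alpha$ with $e^{i\alpha}F_\zeta(s)\ge0$, we get
$$(1-L^{-1})|F_\zeta|\le\vartheta F_0+\sum_{n<|k|<L}|F_{k\zeta}|.$$
Each term of the last sum tends to $0$ in $L^2$, because $\nu$ is supported in $|\xi|\le1$.

Take norms in $L^2(\varphi\,ds)$ with $\varphi\ge0$ continuous. Letting $h\to0$ and then $L\to\infty$ gives
$$\int\varphi(s)\Phi_r(s,\zeta)\,d\bar\nu\le\vartheta^2\int\varphi(s)\Phi_r(s,0)\,d\bar\nu.$$
The bound $|F_\zeta|\le F_0$ gives the same inequality for every $\zeta$, with $1$ in place of $\vartheta$. So the asserted inequalities hold almost everywhere for each fixed $\zeta$. Since $\Phi_r$ is continuous in $\zeta$, the null set can be chosen independent of $\zeta$. \qed

\section{Proof of Proposition \ref{CRIT}}

If the conclusion fails, some sequence of eigenfunctions satisfies the hypotheses of Proposition \ref{POS}. Let $\nu$ be the resulting measure. For $I\subset H$ put
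$$q_r(I)=\int_{I\times\R}\Lambda(\xi/r)^2d\nu=\int_I\Phi_r(s,0)\,d\bar\nu(s).$$
We will show that $q_r(G)=0$ for small $r$.

\subsection{Transport along a chain}

A step from $x$ to $x'$, with final component $\xi_0$, extends to steps from $s$ to $\psi(s)$ for $s$ near $x$. Since $H$ is geodesic, the variation field is the Jacobi field used to define $j$. Hence
\begin{equation}\label{expand}
J:=|\psi'(x)|=j/\gamma(\xi_0)>1.
\end{equation}
The cost \eqref{cost} equals $\kappa J$, where $\kappa=\theta(\xi_0)^2\gamma(\xi_0)^{\pm1}$. For a chain, we define $\psi$ by composition and $J,\kappa$ by multiplication.

\begin{lem}\label{STEP}
Given a chain starting at $x$ and $\epsilon>0$, there is a neighborhood $\mathcal U$ of $x$ with the following property. If $I\subset \mathcal U$ is a compact interval and $I'$ is a neighborhood of $\psi(I)$, then
$$q_r(I)\le(1+\epsilon)\,\kappa\,q_r(I')\qquad\text{for all sufficiently small }r.$$
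\end{lem}

\begin{proof}
It suffices to treat one step, since the intermediate intervals of a chain can be enlarged by arbitrarily small amounts. Let $\Pi$ be the Poincar\'e map along the step, defined near $(x,0)\in B^*H$. It sends $\{\xi=0\}$ onto a graph $\{\xi'=\zeta(s')\}$ with $\zeta(x')=\xi_0$. Write $(s',\xi')=\Pi(s,\xi)$. Then $\xi'-\zeta(s')$ vanishes at $\xi=0$, and there
$$\partial_\xi\big(\xi'-\zeta(s')\big)=\frac{\det d\Pi}{\psi'(s)}.$$
Since $|\det d\Pi|=1$ and $J>1$, it follows that $|\xi'-\zeta(s')|\le|\xi|$ near $(x,0)$.

We may shrink $I'$ so that it lies close to $x'$. For small $r$, the set $\Pi(I\times[-r,r])$ lies over $I'$. The map $\Pi$ preserves $m$, and $\nu=2\gamma^{\mp1}m$ on $B^*H$. So if $\mathcal U$ is small enough,
$$q_r(I)\le(1+\epsilon)\gamma(\xi_0)^{\pm1}\int_{I'}\Phi_r\big(s',\zeta(s')\big)\,d\bar\nu(s').$$
If $\xi_0\ne0$ and $n=\lfloor1/|\xi_0|\rfloor$, then $(n+1)|\xi_0|>1$. Hence \eqref{fejer} applies for $s'$ near $x'$ and $r$ small, and bounds the integrand by $\theta(\xi_0)^2\Phi_r(s',0)$. If $\xi_0=0$, the same bound is the first inequality of Proposition \ref{POS}.
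\end{proof}

\subsection{Completion of the proof of Proposition \ref{CRIT}}

The cost of a chain is upper semicontinuous in its starting point. By compactness, the chains in the return condition can therefore be chosen with costs bounded by a single constant less than $1$. By concatenating them, we obtain from each $x\in G$ a chain to the interior of $G$ with $\kappa J\le\frac1{24}$.

Choose a neighborhood $\mathcal U_x$ on which Lemma \ref{STEP} holds with $\epsilon=1$, on which $|\psi'|\le2J$, and which $\psi$ maps into the interior of $G$. Finitely many $\mathcal U_x$ cover $G$. Cover each component of $H$ by consecutive closed intervals of length $\delta$, of which the last may overlap the first. Let $\mathcal I$ be the family of those which meet $G$. We fix $\delta$ so small that each $I\in\mathcal I$ lies in one of the chosen $\mathcal U_x$.

For such an $I$, the image $\psi(I)$ has a neighborhood $I'\subset G$ which is an interval of length at most $3J\delta$. It is covered by at most $3J+3\le6J$ members of $\mathcal I$. Hence, for small $r$,
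$$q_r(I)\le12\kappa J\max_{I_1\in\mathcal I}q_r(I_1)\le\tfrac12\max_{I_1\in\mathcal I}q_r(I_1).$$
As $\mathcal I$ is finite, one value of $r$ serves for all $I$. The maximum must then vanish, and so $q_r(G)=0$.

Since $\Phi_r(s,\zeta)\le\Phi_r(s,0)$ for all $\zeta$, we get $\nu_s=0$ for almost every $s\in G$. Thus $m(G\times(-1,1))=0$. But $G$ has an interior point, so $\mu$ vanishes on an open flow box. This contradicts Theorem \ref{support}. \qed

\section{Proof of Proposition \ref{GEO}}

Until \S\ref{LONG}, the curvature is $-1$ and we work in $\mathbb H^2$.

\subsection{Triangles in the even case}

We take $G=H$. By symmetry it is enough to consider steps within $\mathcal T$. Let $a_k$ be the hyperbolic sine of the distance to the line of side $k$. The function $W=a_1+a_2+a_3$ is positive and continuous on $\mathcal T$. We will find $\kappa_0<1$ and, from each point $x$ of each side, a step to some $x'$ with
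\begin{equation}\label{lyap}
\text{cost}\le\kappa_0\,W(x')/W(x).
\end{equation}
Long chains of such steps then have cost less than $1$.

Let $\alpha_{kl}$ be the angle between sides $k$ and $l$, and let $C_{kl}=\cos\alpha_{kl}$. Each $C_{kl}$ is either $0$ or at least $\frac12$. Let $x$ lie on side $1$. The orthogonal projections of the other two sides cover side $1$. A side perpendicular to side $1$ projects to a single point, which is also in the projection of the remaining side. So we may assume that $x$ is the projection of a point $x'$ on side $3$, with $C_{13}>0$. Our step is the segment from $x$ to $x'$.

Write $a_1=\sinh d$ and $a_2$ for the values at $x'$. In the hyperboloid model, $a_k$ is the inner product with the inward unit normal $\mathbf n_k$ of side $k$. We have $\langle \mathbf n_k,\mathbf n_l\rangle=-C_{kl}$ for $k\neq l$, and $x=(x'-a_1\mathbf n_1)/\cosh d$. Therefore
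\begin{equation}\label{proj}
W(x)\cosh d=a_2+(C_{12}+C_{13})a_1\le W(x')\Big(1+\frac{C_{12}\,a_1}{a_1+a_2}\Big).
\end{equation}

For $k=1,2$, let $r_k$ be the distance from $x'$ to the common vertex of sides $k$ and $3$. Then $a_k=\sin\alpha_{k3}\sinh r_k$. Put
$$p=\sin\alpha_{13}\cosh r_1\ge a_1.$$
Differentiating $d$ along side $3$ gives $|\xi|=p/\cosh d$, and hence $\gamma(\xi)=C_{13}/\cosh d$. In particular $\sin\alpha_{13}\le|\xi|<1$ and $p\le|\xi|/\gamma(\xi)$. The law of cosines for angles gives
$$C_{12}\le C_{12}+C_{13}C_{23}=\sin\alpha_{13}\sin\alpha_{23}\cosh(r_1+r_2)\le p\Big(a_2+\sqrt{1+a_2^2}\Big).$$
If $C_{12}\ge\frac12$, it follows that $a_2\ge\frac12(C_{12}/p-p/C_{12})$, and so $p+a_2\ge C_{12}/(2p)$. In that case, and trivially if $C_{12}=0$,
$$\frac{C_{12}\,a_1}{a_1+a_2}\le\frac{C_{12}\,p}{p+a_2}\le\min(1,2p^2).$$

By \eqref{proj}, the cost is at most $\theta(\xi)^2\big(1+\min(1,2p^2)\big)$ times $W(x')/W(x)$. Let $n=\lfloor1/|\xi|\rfloor$. If $n=1$, this factor is at most $\frac12$. If $n\ge2$, then $p^2\le1/(n^2-1)$, and the factor is at most
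$$\cos^2\Big(\frac{\pi}{n+2}\Big)\Big(1+\frac2{n^2-1}\Big)<1.$$
The last inequality says that $2/(n^2-1)<\tan^2\frac{\pi}{n+2}$. This is clear for $n=2$, and for $n\ge3$ it follows from $2(n+2)^2<\pi^2(n^2-1)$. Only finitely many $n$ occur, since $|\xi|\ge\sin\alpha_{13}$. This proves \eqref{lyap}.

\subsection{Thin necks and thin corners}\label{THIN}

The remaining cases are treated together. The odd cost is the larger one, so we estimate only that.

\medskip\noindent{\it Necks.} Assume (b) of Theorem \ref{main}, and let $\ell$ be the length of the underlying primitive geodesic. Short primitive closed geodesics are simple and pairwise disjoint \cite[Ch.~4]{Bu}. Ours meets its image under $\sigma$, so it is invariant, and hence perpendicular to $H$.

Let $\Gamma$ be the deck group, let $\mathcal C$ be a lift of this geodesic, and let $\mathcal C'$ be a nearest other lift, at distance $d_0$. The collar theorem \cite[Theorem 4.1.1]{Bu} gives $\sinh(d_0/2)\ge1/\sinh(\ell/2)$. On the other hand, the collar of half-width $d_0/2$ embeds in $M$, so $2\ell\sinh(d_0/2)\le4\pi(\gen-1)$. Thus
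\begin{equation}\label{dist}
\ell^{-2}\le e^{d_0}\le A_0\ell^{-2},
\end{equation}
with $A_0=C\gen^2$ and $C$ absolute.

\medskip\noindent{\it Corners.} Let $\mathcal C$ be a vertex of $\mathcal T$ with smallest angle $\ell/2$. Let $\Gamma$ be the triangle group, and let $\mathcal C'$ be the mirror image of $\mathcal C$ in the opposite side, at distance $d_0$. The altitude from $\mathcal C$ divides the angle $\ell/2$ into parts $\delta_1,\delta_2$. The other two angles $\alpha_1,\alpha_2$ satisfy $\cos\alpha_k=\cosh(d_0/2)\sin\delta_k$. Some $\alpha_k$ is at most $\pi/3$, and some $\delta_k$ is at least $\ell/4$. So \eqref{dist} holds with $A_0=16\pi^2$.

\medskip
We will prove the return condition whenever $A_0\ell$ is less than a small absolute constant. This covers (b) for $g=g_0$, and all but finitely many triangles. Below, $c$ and $C$ denote positive absolute constants.

Take Fermi, resp.\ polar, coordinates $(\rho,t)$ about $\mathcal C$. The metric is $d\rho^2+w(\rho)^2dt^2$, with $w=\cosh$ for a neck and $w=\sinh$ for a corner. The map $t\mapsto t+\ell$ belongs to $\Gamma$, and we arrange that the lines $t\in\ell\mathbb Z$ lie over $H$. Let $oo'$ be the shortest segment from $\mathcal C$ to $\mathcal C'$. After choosing the sign of $\rho$ and shifting $t$ by a multiple of $\ell$, we may assume that it is
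$$\{t=t_0,\ 0\le\rho\le d_0\},\qquad\sqrt\ell\le t_0\le\sqrt\ell+\ell.$$

For $\rho>0$ we use the coordinate $z=-\log\tanh\rho$, for which $dz/d\rho=-2\sinh z$. By the trigonometry of Lambert quadrilaterals, resp.\ right triangles, the geodesic perpendicular to $\{t=0\}$ at the point $z$ meets the line with coordinate $t$ at
\begin{equation}\label{shift}
z'=z-\tau(t),\qquad\tau(t)=\log\cosh t,\quad\text{resp.}\quad\tau(t)=-\log\cos t,
\end{equation}
as long as $z'>0$. By Clairaut's relation and by differentiating \eqref{shift},
\begin{equation}\label{clairaut}
\gamma(\xi)=\frac{w(\rho)}{w(\rho')},\qquad J=\frac{\sinh z}{\sinh z'}.
\end{equation}

Let $G_0=\{t=0,\ 2\le z\le3\}$, an arc of fixed length contained in $\{0<\rho<1\}$. Let $G\subset H$ be the image of $\Gamma G_0$. It suffices to construct a chain from each point of $G_0$. The chain will leave the thin part in many short steps of very small total cost, and then come back in one long step.

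\subsection{The long step}

There is a $\Gamma$-image $G'$ of $G_0$, attached to $\mathcal C'$, whose $t$-coordinate about $\mathcal C'$, measured from $o'o$, lies in $[1,2]$. It is within distance $3$ of $o'$. Let $V\subset\{t=0\}$ be the orthogonal projection of the interior of $G'$.

\begin{lem}\label{BACK}
In the coordinate $z$, the set $V$ is an interval contained in $[\ell/3,\ell]$, of length at least $c\ell^3/A_0$. From each of its points there is a step to the interior of $G'$ of cost at most $CA_0\ell^{-2}$.
\end{lem}

\begin{proof}
By \eqref{dist}, a point $x'\in G'$ has $z=O(\ell^4)$ and $t=t_0+O(\ell^2)$. By \eqref{shift}, its projection $x$ has $z=(\frac12+o(1))\ell$ as $\ell\to0$. In particular $\rho(x)\le\log(1/\ell)$. The length of $xx'$ is $d\le d_0+4$.

We claim that $xx'$ meets $G'$ at an angle bounded below. Let $\omega$ be the ideal endpoint of the ray from $o'$ through $o$. The line containing $G'$ and the line $o'o$ are distinct, and both are perpendicular to $\mathcal C'$, resp.\ pass through it. So the first does not end at $\omega$. Up to isometry, the pair $(G',\omega)$ ranges over a compact family independent of $\ell$. Hence the geodesics from $\omega$ meet $G'$ at angles bounded below.

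Now join $x$ to $\omega$ by following $\{t=0\}$ to $\mathcal C$, then $\mathcal C$ to $o$, and then the ray from $o$ to $\omega$. This path has at most three geodesic pieces, and each stays at distance at least $\log(1/\ell)-3$ from $x'$. So it subtends an angle $O(\ell)$ at $x'$, and the claim follows.

Thus $\gamma(\xi)\ge c$ for the step $xx'$. By \eqref{cost} and \eqref{expand}, both its cost and its $J$ are at most $Ce^{d_0}\le CA_0\ell^{-2}$. The bound on $J$ shows that $V$ has arclength at least $c\ell^2/A_0$. Finally, $|dz/d\rho|\ge\ell/2$ on $V$.
\end{proof}

\subsection{The short steps}

We must reach the small interval $V$ from \emph{every} point of $G_0$. By \eqref{shift}, steps which advance $t$ by $\ell$ or by $2\ell$ decrease $z$ by $\tau_1=\tau(\ell)$ or by $\tau_2=\tau(2\ell)$. We can aim because $\tau_2$ is close to $4\tau_1$ without being equal to it. Indeed, Taylor expansion gives
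$$\tau_1\sim\ell^2/2,\qquad|\tau_2-4\tau_1|\sim\ell^4.$$
For each integer $k\geq 0$, the possible total decreases include
$$(k-4l)\tau_1+l\tau_2=k\tau_1+l(\tau_2-4\tau_1),\qquad0\le l\le k/4.$$
If $k\tau_1\ge\frac32$, this is an arithmetic progression with gap $(1+o(1))\ell^4$ and with total length at least $(\frac34+o(1))\ell^2>\tau_1$. The progressions for consecutive $k$ therefore overlap. Hence the possible decreases meet every subinterval of $[\frac74,3]$ of length $2\ell^4$.

If $A_0\ell$ is small, then $V$ has $z$-length greater than $2\ell^4$, by Lemma \ref{BACK}. So each $z_0\in[2,3]$ is joined by a chain of short steps to a point $z_1$ of a $\Gamma$-translate of $V$.

It remains to estimate the cost. Along this chain $z\ge\ell/3$, and each step changes $z$ by $O(\ell^2)$. The function $w^{-2}$ equals $1-e^{-2z}$, resp.\ $e^{2z}-1$. So \eqref{clairaut} gives $\xi^2=O(\ell)$ at each step. For small $\xi$,
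$$\theta(\xi)^2=1-\pi^2\xi^2+O(|\xi|^3)\le(1-\xi^2)^9=\gamma(\xi)^{18}.$$
The odd cost $\theta^2J/\gamma$ of a short step is thus at most $\gamma^{17}J$. By \eqref{clairaut} these bounds telescope. If $\rho_0,\rho_1$ correspond to $z_0,z_1$, their product is
$$\Big(\frac{w(\rho_0)}{w(\rho_1)}\Big)^{17}\frac{\sinh z_0}{\sinh z_1}\le C\ell^{15/2}.$$
Appending the long step, we obtain a chain to the interior of $G$ whose cost is at most $CA_0\ell^{11/2}<1$. This is the return condition.

\subsection{Completion of the proof of Proposition \ref{GEO}}\label{LONG}

We check that (a) implies (b) in Theorem \ref{main}. Let $\epsilon$ be the length of a shortest geodesic arc perpendicular to $H$ at both ends. This arc and its mirror image form a closed geodesic of length $2\epsilon$ crossing $H$.

Cut $M$ along $H$. The resulting surface has boundary length $2|H|$ and Euler characteristic $2-2\gen$. It retracts onto the cut locus of its boundary, which is a geodesic graph with vertices of degree at least $3$ \cite{BE}. This graph therefore has at most $6(\gen-1)$ edges. Each edge lifts into the bisector of two lifts of $H$, a line at distance at least $\epsilon/2$ from both. So it projects onto an interval of length at most $2\log\coth(\epsilon/4)$ in each of them. These intervals cover the boundary, whence
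$$|H|\le12(\gen-1)\log\coth(\epsilon/4).$$
If $|H|\ge C_0\gen\log\gen$ with $C_0$ large, this forces $2\epsilon\le\epsilon_0\gen^{-2}$.

Finally we perturb the metric. For $g_0$, finitely many chains and their neighbors serve for all points of $G$. Each of their steps has positive length and ends transversally. It therefore persists under a $C^2$-small change of the invariant metric, for which $H$ is still geodesic. Its endpoint and the quantities $\xi$ and $j$ vary continuously, and $\theta$ is upper semicontinuous. Hence the return condition holds in a $C^2$ neighborhood of $g_0$. \qed

\section{Conclusion of proof}\label{CONCLUSION}

The following is a version of the topological argument of \cite{GRS,JZ}. We include a proof that does not require the fixed set to separate.

\begin{lem}\label{TOP}
If $u\circ\sigma=\pm u$ and the Cauchy datum of $u$ has $n$ zeros on $\Fix(\sigma)$, then $N(u)\ge\frac n2+1-2\gen$.
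\end{lem}

\begin{proof}
At a zero of $u$ the leading Taylor term is a harmonic polynomial, and the nodal set $Z$ is a finite graph whose degree at each point is twice the order of vanishing \cite{Ch}. At a point of $\Fix(\sigma)$, the leading term is a non-zero multiple of $\operatorname{Re}(s+iy)^k$, resp.\ $\operatorname{Im}(s+iy)^k$. So the zeros of $f$ are isolated. The exact sequence
$$0\to H_2(M)\to H_2(M,Z)\to H_1(Z)\to H_1(M),$$
in which $H_2(M,Z)$ has rank $N(u)$, gives $N(u)\ge b_1(Z)+1-2\gen$.

If $u$ is odd, each zero of $f$ is a vertex of degree at least $4$, and no vertex has degree less than $2$. Counting edges and vertices gives $b_1(Z)\ge n$. If $u$ is even, $\sigma$ acts on $Z$ with exactly $n$ fixed points, and the Lefschetz formula gives $n\le b_0(Z)+b_1(Z)$. Every component of $Z$ contains a cycle, so $n\le2b_1(Z)$.
\end{proof}

By Propositions \ref{CRIT} and \ref{GEO}, each eigenfunction in Theorem \ref{main} with $\lambda$ large has a Cauchy datum with at least $c\lambda^{1/4}$ sign changes on $\Fix(\sigma)$. Lemma \ref{TOP} then gives $N(u)\ge c_g\lambda^{1/4}$. Since $N(u)\ge1$, we can decrease $c_g$ so as to include the remaining eigenvalues. This proves Theorem \ref{main}.

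A Neumann, resp.\ Dirichlet, eigenfunction of $\mathcal T$ extends by reflection to an even, resp.\ odd, eigenfunction $u$ of $M=\Gamma_0\backslash\mathbb H^2$. In the cases covered by Proposition \ref{GEO}, and for $\lambda$ large, some $\sigma\in\mathcal S$ accounts for at least $c\lambda^{1/4}/|\mathcal S|$ sign changes. Lemma \ref{TOP} gives $N(u)\ge c'\lambda^{1/4}$. Every nodal domain of $u$ contains a nodal domain of one of the $[\Gamma:\Gamma_0]$ copies of $\mathcal T$. Dividing by this index proves Theorem \ref{tri}. \qed

\end{document}
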